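# Existence of localized solutions for a class of quasi-periodic Schrödinger and polyharmonic equations

Claude

*Autonomous unpublished manuscript*

ABSTRACT

Superlinear elliptic equations of any even order with real analytic quasi-periodic coefficients are studied in every dimension. Infinitely many finite energy solutions are obtained for every phase, provided zero is not in the spectrum of the linear part. No Diophantine, smallness, symmetry or nondegeneracy condition is required. The proof combines a moving penalization with a finiteness property of subanalytic functions.

## 1. Introduction

Much work has been devoted to the equation

$$-\Delta u+V(x)u=f(x,u),\qquad u\in H^1(\mathbb R^N),\tag{1.1}$$

where $f$ is superlinear and subcritical and the coefficients have no limit at infinity. Periodic coefficients were treated by Coti Zelati and Rabinowitz [6] when $V>0$, and by Pankov [14] and Szulkin and Weth [21], among others, when zero lies in a spectral gap. In that setting a Palais–Smale sequence can be translated back to the origin without changing the equation. For almost periodic coefficients, the same procedure only solves some limit of translates of (1.1).

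For $N=1$, Serra, Tarallo and Terracini [18] proved that the given almost periodic equation has homoclinic solutions. Multibump solutions were then found by Coti Zelati, Montecchiari and Nolasco [5], and solutions in spectral gaps by Pankov [15]. These arguments depend on the topology of the line. In [19], Spradlin exhibits the obstacle to extending them: an almost periodic function of several variables need not have a local minimum. For $N\geqslant2$, solutions are known under a symmetry assumption [20] and for generic coefficients [2]. In the semiclassical regime, a well of the potential yields solutions by the penalization method of del Pino and Felmer [8], which Pimenta and Soares [16] carried over to biharmonic equations.

To our knowledge, existence for $N\geqslant2$ has remained open even for the cubic equation with an arbitrary trigonometric polynomial as potential. This is the usual model for solitons in photonic quasicrystals and quasi-periodic optical lattices, which have been studied numerically [1,17] and experimentally [11].

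We settle the question for real analytic quasi-periodic coefficients. We consider

$$\begin{cases}(-\Delta)^m u+V(\theta+Ax)u=\kappa f(\theta+Ax,u)&\text{in }\mathbb R^N,\\ u\in H^m(\mathbb R^N),\end{cases}\tag{1.3}$$

where $m,N\geqslant1$, $\kappa=\pm1$, the phase $\theta$ belongs to $\mathbb T^n=\mathbb R^n/\mathbb Z^n$, and $A:\mathbb R^N\to\mathbb R^n$ is linear. We take $A\mathbb R^N$ dense in $\mathbb T^n$, since otherwise the torus can be replaced by the closure of the orbit. The hypotheses are:

$(V_1)$ $V$ is real analytic on $\mathbb T^n$.

$(V_2)$ The spectrum of $(-\Delta)^m+V(\theta+Ax)$, which is independent of $\theta$, does not contain $0$. If $\kappa=-1$, it contains a negative number.

$(f_1)$ $f$ is real analytic on $\mathbb T^n\times\mathbb R$.

$(f_2)$ $f(\theta,0)=\partial_sf(\theta,0)=0$.

$(f_3)$ $|f(\theta,s)|\leqslant C(1+|s|^p)$ for some $p>1$ with $(N-2m)p<N+2m$.

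$(f_4)$ $F(\theta,s)/s^2\to+\infty$ uniformly in $\theta$ as $|s|\to\infty$, where $F(\theta,s)=\int_0^sf(\theta,t)\,dt$.

$(f_5)$ $s\mapsto f(\theta,s)/|s|$ is strictly increasing on $(-\infty,0)$ and on $(0,\infty)$.

For analytic $h>0$, these include $h(\theta)s^3$ when $N<4m$. In every dimension they include $h(\theta)s\log(1+s^2)$, which violates the Ambrosetti–Rabinowitz condition. The energy is

$$I_\theta(u)=\frac\kappa2\int_{\mathbb R^N}\big(|(-\Delta)^{m/2}u|^2+V(\theta+Ax)u^2\big)\,dx-\int_{\mathbb R^N}F(\theta+Ax,u)\,dx.$$

**Theorem 1.1.** *Let $(V_1)$, $(V_2)$ and $(f_1)$–$(f_5)$ be satisfied. There is $c>0$ such that all nontrivial solutions of (1.3), for all phases, have energy at least $c$, and the following holds. For each $\epsilon>0$ there is $\ell>0$ such that, for every $\theta\in\mathbb T^n$ and $y\in\mathbb R^N$, problem (1.3) has a smooth solution $u$, vanishing at infinity, with*

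$$c\leqslant I_\theta(u)<c+\epsilon$$

*and with all maximum points of $|u|$ in $B_\ell(y)$. In particular, (1.3) has infinitely many solutions for every phase.*

For the model equation, the nonlinearity need not be analytic in $u$.

**Theorem 1.2.** *Let $h>0$ be real analytic on $\mathbb T^n$, $p>1$ and $(N-2)p<N+2$. Then the conclusions of Theorem 1.1 hold, with positive solutions, for*

$$-\Delta u+u=h(\theta+Ax)|u|^{p-1}u\quad\text{in }\mathbb R^N.$$

Our strategy comes from [16]. There a penalized problem is solved first. The penalization is then removed through a uniform decay property, which follows from compactness on the Nehari manifold and $L^p$ estimates rather than from a maximum principle. This suits (1.3), where no maximum principle is available for higher order operators or in a spectral gap. We use an integral penalization, of the kind introduced in [4], on the generalized Nehari manifold of [14,21].

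The difficulty is that no well of $V$ indicates where the penalization should be placed. We therefore let it move. If it is active at a minimizer, uniform decay shows that a bounded displacement strictly lowers the penalized level. The example in [19] suggests that such a descent could go on forever. We prove that the level is a subanalytic function of the phase, and we deduce from a theorem of Marker and Steinhorn [13] that the descent stops after a bounded number of steps. This step needs analyticity, and general almost periodic coefficients are not covered.

Section 2 contains the variational setting, the uniform decay and the solution of the penalized problem. In Section 3 we study the penalized level and remove the penalization.

## 2. Preliminary results

Unless indicated, integrals and function spaces are taken over $\mathbb R^N$, and $\|\cdot\|$ is the norm of $H^m$. We write $f_\theta(u)=f(\theta+Ax,u)$, and similarly for other functions on $\mathbb T^n\times\mathbb R$.

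Put $L_\theta=\kappa((-\Delta)^m+V(\theta+Ax))$. By $(V_1)$, $(V_2)$ and elliptic regularity, $L_\theta:H^{k+2m}\to H^k$ is an isomorphism for every integer $k$, and it depends analytically on $\theta$.

Let $Q_\theta$ be the spectral projection of $\kappa L_\theta$ associated with its negative spectrum. It is a Riesz integral over a fixed bounded contour, so it maps $H^k$ into $H^{k+2m}$ and is analytic in $\theta$. Since $Q_\theta^2=Q_\theta$, it maps $H^{-k}$ into $H^k$ for every $k$, with bounds uniform in $\theta$.

The positive spectral projection $P_\theta$ of $L_\theta$ equals $1-Q_\theta$ if $\kappa=1$ and $Q_\theta$ if $\kappa=-1$. We write $u^+=P_\theta u$ and $u^-=u-u^+$. This gives a splitting $H^m=E_\theta^+\oplus E_\theta^-$ with $E_\theta^+\ne\{0\}$, orthogonal for the norm

$$\|u\|_\theta^2=\langle L_\theta u^+,u^+\rangle-\langle L_\theta u^-,u^-\rangle.$$

These norms depend continuously on $\theta$ and are uniformly equivalent to $\|\cdot\|$. For $a\geqslant0$, let

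$$I_{\theta,a}(u)=\frac{1+a}2\|u^+\|_\theta^2-\frac12\|u^-\|_\theta^2-\int F_\theta(u),$$

so that $I_{\theta,0}=I_\theta$. The translations $\tau_yu=u(\cdot+y)$ satisfy

$$I_{\theta+Ay,a}(\tau_yu)=I_{\theta,a}(u),\qquad P_{\theta+Ay}\tau_y=\tau_yP_\theta.\tag{2.1}$$

For every $\eta>0$ there is $C_\eta$ with

$$|f(\theta,s)|\leqslant\eta|s|+C_\eta|s|^p.\tag{2.2}$$

In this section we use only the continuity of $f$, (2.2), $(f_4)$ and $(f_5)$. They imply that $F$ and $G:=\frac12sf-F$ are positive for $s\neq0$. Define

$$S_\theta=\{w\in E_\theta^+;\ \|w\|_\theta=1\},\qquad \hat E_\theta(w)=\{tw+v;\ t\geqslant0,\ v\in E^-_\theta\},$$

$$\mathcal N_\theta=\{u;\ u^+\ne0,\ I_\theta'(u)=0\text{ on }\mathbb Ru\oplus E_\theta^-\}.$$

On $\mathcal N_\theta$ we have $I_\theta(u)=\int G_\theta(u)$. Since $sf\geqslant0$, a nonzero critical point of $I_{\theta,a}$ cannot lie in $E_\theta^-$. In particular, $\mathcal N_\theta$ contains all nontrivial solutions of (1.3).

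The first lemma is the reduction of Szulkin and Weth [21]. We include the argument because the phase must be allowed to vary.

**Lemma 2.1.**

(i) *If $u^+\neq0$ and $I'_{\theta,a}(u)=0$ on $\mathbb Ru\oplus E^-_\theta$, then $u$ is the only maximum point of $I_{\theta,a}$ on $\hat E_\theta(u^+)$.*

(ii) *For $w\in S_\theta$, the functional $I_\theta$ has exactly one maximum point $U_\theta(w)$ on $\hat E_\theta(w)$, and $U_\theta(w)\in\mathcal N_\theta$. Setting $\Psi_\theta=I_\theta\circ U_\theta$, we have*

$$c:=\inf_{\theta\in\mathbb T^n}\ \inf_{S_\theta}\Psi_\theta>0.$$

(iii) *If $\theta_j\to\theta$, $w_j\in S_{\theta_j}$ and $w_j\rightharpoonup w\ne0$, then $\{U_{\theta_j}(w_j)\}$ is bounded. If $w_j\to w$, it converges to $U_\theta(w)$.*

(iv) *$\Psi_\theta\in C^1(S_\theta)$, and $\Psi_\theta'(w)\varphi=\|u^+\|_\theta\, I_\theta'(u)\varphi$ for $\varphi\in T_wS_\theta$, where $u=U_\theta(w)$.*

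**Proof.** By [21, Lemma 2.2], for $t\geqslant0$ and real $s,r$ with $ts+r\neq s$,

$$f(\theta,s)\Big(\frac{t^2-1}2s+tr\Big)+F(\theta,s)-F(\theta,ts+r)<0.$$

This gives (i), because for $v\in E_\theta^-$,

$$I_{\theta,a}(tu+v)-I_{\theta,a}(u)=-\frac12\|v\|_\theta^2+\int\Big[f_\theta(u)\Big(\frac{t^2-1}2u+tv\Big)+F_\theta(u)-F_\theta(tu+v)\Big].$$

Now let $\theta_j\to\theta$, $w_j\rightharpoonup w\neq0$, and take $u_j\in\hat E_{\theta_j}(w_j)$ with $I_{\theta_j}(u_j)\geqslant0$. We claim that $\{u_j\}$ is bounded. Otherwise, along a subsequence, $\|u_j\|\to\infty$ and $v_j=u_j/\|u_j\|_{\theta_j}\rightharpoonup v$. Since $\|v_j^+\|^2_{\theta_j}\geqslant1/2$, the function $P_\theta v$ is a nonzero multiple of $w$. Thus $v\ne0$, and $(f_4)$ and Fatou's lemma give the contradiction

$$0\leqslant\frac12-\int\frac{F_{\theta_j}(u_j)}{\|u_j\|^2_{\theta_j}}\to-\infty.$$

If in addition $w_j\to w$ and $u_j\rightharpoonup u$, then $u\in\hat E_\theta(w)$ and $u_j^+\to u^+$. Lower semicontinuity of the other two terms of the energy gives

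$$\limsup_{j\to\infty} I_{\theta_j}(u_j)\leqslant I_\theta(u),\tag{2.3}$$

and $I_{\theta_j}(u_j)\to I_\theta(u)$ is possible only if $u_j\to u$.

By (2.2), $I_\theta(rw)\geqslant r^2/4$ for a fixed small $r>0$ and all $\theta$ and $w\in S_\theta$. Applying the preceding observations to a maximizing sequence, and then (i), we obtain (ii).

The boundedness in (iii) has been proved. Suppose $w_j\to w$ and write $U_\theta(w)=tw+v$. Testing with $tw_j+(1-P_{\theta_j})v$ gives $\liminf\Psi_{\theta_j}(w_j)\geqslant\Psi_\theta(w)$. Together with (2.3) and uniqueness, this proves (iii).

Finally, if $U_\theta(w')=t'w'+v'$, then

$$I_\theta(tw'+v)-I_\theta(tw+v)\leqslant\Psi_\theta(w')-\Psi_\theta(w)\leqslant I_\theta(t'w'+v')-I_\theta(t'w+v').$$

Assertion (iv) follows from (iii) and the mean value theorem. □

By (i), every nontrivial solution of (1.3) has energy at least $c$.

**Lemma 2.2.** *There are $M,\rho>0$ such that $w\in S_\theta$ and $\Psi_\theta(w)\leqslant c+1$ imply*

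$$\int w^2\geqslant4\rho,\qquad\|U_\theta(w)\|\leqslant M,\qquad\|U_\theta(w)^+\|_\theta^2\geqslant2c.$$

*Moreover, for any sequence $\{w_j\}$ of such functions there are $z_j\in\mathbb Z^N$ such that a subsequence of $\{\tau_{z_j}w_j\}$ has a nonzero weak limit.*

**Proof.** By (2.2),

$$c+1\geqslant I_\theta(tw)\geqslant \frac{t^2}4-Ct^{p+1}\|w\|_{L^{p+1}}^{p+1}\quad\text{for all }t>0.$$

Choosing $t$ large bounds $\|w\|_{L^{p+1}}$ from below. Interpolation gives the first inequality, and Lions's lemma [12, Lemma I.1] gives the last assertion. The bound $M$ follows from that assertion, (2.1), the compactness of $\mathbb T^n$ and Lemma 2.1(iii). The third inequality holds because $I_\theta(u)\leqslant\frac12\|u^+\|_\theta^2$. □

Given $\zeta\in C_0^\infty(\mathbb R^N)$ and $a,b\in\mathbb R$, set

$$\mathcal F(\theta,a,b,u)=L_\theta(u+aP_\theta u)-bP_\theta(\zeta P_\theta u)-f_\theta(u)\in H^{-m}.$$

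For $a\geqslant0$ we have $\mathcal F(\theta,a,0,u)=I_{\theta,a}'(u)$.

**Lemma 2.3.** *Suppose that $(\theta_j,a_j,b_j)\to(\theta,a,b)$ with $a\geqslant0$, that $u_j\rightharpoonup u$ in $H^m$, and that $\mathcal F(\theta_j,a_j,b_j,u_j)\to0$. If*

$$\limsup_{j\to\infty}\int G_{\theta_j}(u_j)<c+\int G_\theta(u),\tag{2.4}$$

*then $u_j\to u$ in $H^m$.*

**Proof.** If $u_j\to u$ in $L^{p+1}$, then (2.2) gives $f_{\theta_j}(u_j)\to f_\theta(u)$ in $H^{-m}$. Also $\zeta P_{\theta_j}u_j$ converges in $L^2$. As $L_\theta(1+aP_\theta)$ is invertible, $u_j$ converges strongly.

Otherwise, Lions's lemma provides, along a subsequence, $|y_j|\to\infty$ with

$$\tau_{y_j}u_j\rightharpoonup v\neq0,\qquad\theta_j+Ay_j\to\theta'.$$

The translates of the term containing $\zeta$ tend weakly to zero, so $I'_{\theta',a}(v)=0$. By Lemma 2.1(i),

$$\int G_{\theta'}(v)=I_{\theta',a}(v)=\max_{\hat E_{\theta'}(v^+)}I_{\theta',a}\geqslant\max_{\hat E_{\theta'}(v^+)}I_{\theta'}\geqslant c.$$

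Applying Fatou's lemma on $B_r(0)\cup B_r(y_j)$ and letting $r\to\infty$, we contradict (2.4). □

The next result is the uniform decay of low energy states. It corresponds to [16, Lemmas 3.2 and 3.3].

**Lemma 2.4.** *There are $R>0$ and $\delta_0\in(0,1)$ such that, if $w\in S_\theta$ and $\Psi_\theta(w)\leqslant c+\delta_0$, then*

$$\int_{\mathbb R^N\setminus B_R(z)}w^2\leqslant\rho\quad\text{for some }z\in\mathbb Z^N.\tag{2.5}$$

**Proof.** If not, there are $w_j\in S_{\theta_j}$ with $\Psi_{\theta_j}(w_j)\to c$ for which (2.5) fails with $R=j$. Ekeland's principle gives $\tilde w_j\in S_{\theta_j}$ with

$$\|\tilde w_j-w_j\|\to0,\qquad\Psi_{\theta_j}(\tilde w_j)\to c,\qquad\Psi'_{\theta_j}(\tilde w_j)\to0.$$

By Lemmas 2.1(iv) and 2.2, the sequence $u_j=U_{\theta_j}(\tilde w_j)$ is bounded and $I'_{\theta_j}(u_j)\to0$. After integer translations and passage to a subsequence, $\theta_j\to\theta$ and $u_j\rightharpoonup u\ne0$.

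Since $\int G_{\theta_j}(u_j)\to c$, Lemma 2.3 applies with $a_j=b_j=0$. Hence $u_j$ converges strongly, and so does $w_j$. This contradicts the choice of $w_j$. □

We now fix $\zeta\in C_0^\infty(B_{R+1}(0))$ with $0\leqslant\zeta\leqslant1$ and $\zeta=1$ on $B_R(0)$. The penalization and the penalized level are

$$\Pi(w)=\Big(\max\Big\{0,\,2\rho-\int\zeta w^2\Big\}\Big)^2,\qquad\mu(\theta)=\inf_{S_\theta}(\Psi_\theta+\Pi).$$

If $w$ and $z$ are as in Lemma 2.4, then $\int\zeta(\tau_zw)^2\geqslant3\rho$, so $\Pi(\tau_zw)=0$. Therefore

$$\mu(\theta+Az)\leqslant\Psi_\theta(w).\tag{2.6}$$

In particular, $\inf\mu=c$. The function $\mu$ is also upper semicontinuous: for $w\in S_\theta$ and $\theta_j\to\theta$, apply Lemma 2.1(iii) to $P_{\theta_j}w/\|P_{\theta_j}w\|_{\theta_j}$.

To write the penalized equation, we associate with $w\in S_\theta$ the quantities

$$u=U_\theta(w),\qquad b=\frac{4\sqrt{\Pi(w)}}{\|u^+\|_\theta^2},\qquad a=b\int\zeta w^2.\tag{2.7}$$

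They satisfy

$$a\|u^+\|_\theta^2=b\int\zeta(u^+)^2.\tag{2.8}$$

For any quadruple $(\theta,a,b,u)$ satisfying (2.8), the functionals $\mathcal F(\theta,a,b,u)$ and $I'_\theta(u)$ agree on $\mathbb Ru+E^-_\theta$. Thus, with the choice (2.7), $\mathcal F$ vanishes on that space. On its orthogonal complement $T_wS_\theta$, Lemma 2.1(iv) gives

$$(\Psi_\theta+\Pi)'(w)\varphi=\|u^+\|_\theta\,\langle\mathcal F(\theta,a,b,u),\varphi\rangle.\tag{2.9}$$

By weak compactness, Rellich's theorem and Fatou's lemma,

$$\gamma:=\inf\Big\{\int G_\theta(u);\ \theta\in\mathbb T^n,\ \|u\|\leqslant M,\ \int\zeta(P_\theta u)^2\geqslant2c\rho\Big\}>0.$$

We fix $0<\delta<\min\{\delta_0,\rho^2,\gamma\}$.

**Lemma 2.5.** *If $\mu(\theta)\leqslant c+\delta$, then $\mu(\theta)$ is attained. The quadruples $(\theta,a,b,u)$ associated by (2.7) with all such minimizers have compact closure $\mathcal K$ in $\mathbb T^n\times\mathbb R^2\times H^m$. On $\mathcal K$ we have $\mathcal F=0$, $a,b\geqslant0$ and $u^+\neq0$.*

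**Proof.** Consider $w_j\in S_{\theta_j}$ with

$$\limsup_{j\to\infty}\,(\Psi_{\theta_j}+\Pi)(w_j)\leqslant c+\delta,\qquad(\Psi_{\theta_j}+\Pi)'(w_j)\to0.$$

The associated quadruples are bounded by Lemma 2.2, and $\mathcal F\to0$ along them by (2.9). Pass to a subsequence such that $(\theta_j,a_j,b_j)$ converges to $(\theta,a,b)$ and $u_j\rightharpoonup u$.

For large $j$ we have $\Pi(w_j)<\rho^2$, so $\int\zeta w_j^2>\rho$. Hence $\int\zeta(P_\theta u)^2\geqslant2c\rho$, and $\int G_\theta(u)\geqslant\gamma>\delta$. Thus (2.4) holds and $u_j\to u$.

Applying this to a minimizing sequence given by Ekeland's principle shows that $\mu(\theta)$ is attained. Applying it to a sequence of minimizers gives the compactness. The remaining properties pass to the closure. □

## 3. Removal of the penalization

We first improve the compactness of $\mathcal K$ by means of $L^p$ estimates.

**Lemma 3.1.** *The set $\mathcal K$ is compact in $\mathbb T^n\times\mathbb R^2\times H^k$ for every $k$.*

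**Proof.** Apply $(1+aP_\theta)^{-1}=1-\frac a{1+a}P_\theta$ to the equation $\mathcal F=0$. Since $P_\theta$ is either $Q_\theta$ or $1-Q_\theta$, and $Q_\theta$ is smoothing, we obtain

$$(-\Delta)^mu+u=\alpha f_\theta(u)+Wu+g.\tag{3.1}$$

Here $\alpha$ is a constant with $|\alpha|\leqslant1$, the function $W$ is bounded together with all its derivatives, and $g$ is bounded in every $H^k$. All these bounds are uniform on $\mathcal K$.

The kernel of $((-\Delta)^m+1)^{-1}$ lies in $L^r$ whenever $1\leqslant r<\infty$ and $1-1/r<2m/N$. By $(f_3)$ we can fix

$$0<\nu<\frac{2m}N-\frac{p-1}{p+1}.$$

By (2.2), (3.1) and Young's inequality, a bound for $u$ in $L^q$ with $p+1\leqslant q<\infty$ gives a bound in $L^{\tilde q}$, where $1/\tilde q=\max\{1/q-\nu,0\}$. Finitely many steps give a uniform bound in $L^\infty$.

The composition estimate $\|f_\theta(u)\|_{H^k}\leqslant C_k\|u\|_{H^k}$ now applies. By (3.1) and induction, $u$ is uniformly bounded in every $H^k$. Interpolation with Lemma 2.5 concludes the proof. □

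We regard $\mathbb T^n$ as $(S^1)^n\subset\mathbb R^{2n}$ and use two facts about bounded subanalytic sets.

$(S_1)$ These sets are the bounded definable sets of the o-minimal structure $\mathbb R_{\rm an}$ [9,10]. In particular, they are stable under finite unions, intersections, differences, products and projections, and each is a finite union of locally closed sets.

$(S_2)$ Let $\mathcal D\subset\mathbb T^n\times\mathbb T^n$ be subanalytic, let $\{\sigma_k\}\subset\mathbb T^n$, and let $\mathcal U$ be an ultrafilter on $\mathbb N$. Then the set

$$D=\big\{\xi\in\mathbb T^n;\ \{k;\ (\sigma_k,\xi)\in\mathcal D\}\in\mathcal U\big\}$$

is subanalytic.

Statement $(S_2)$ is the theorem of Marker and Steinhorn [13], that every type over an o-minimal expansion of the real field is definable, applied to the type of $(\sigma_k)$ in the ultrapower of $\mathbb R_{\rm an}$.

**Lemma 3.2.** *The function $\tilde\mu=\min\{\mu,c+\delta\}$ has a subanalytic graph.*

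**Proof.** Fix an integer $k>N/2$. We first check that $\mathcal F$ is real analytic from $\mathbb T^n\times\mathbb R^2\times H^{k+2m}$ to $H^k$.

For each $M'$, the function $f$ extends holomorphically to a complex neighborhood of $\mathbb T^n\times[-M',M']$ and vanishes for $s=0$. By the composition estimate, $(\theta,u)\mapsto f_\theta(u)\in H^k$ is bounded on a complex neighborhood of any real point. Its value at each $x$ is holomorphic in $(\theta,u)$, and point evaluations span a dense subspace of the dual of $H^k$. The map is therefore holomorphic. The same argument applied to $F(\theta,s)/s$ shows that $I_\theta(u)$ is analytic in $(\theta,u)$.

At a point of $\mathcal K$,

$$D_u\mathcal F=L_\theta(1+aP_\theta)-bP_\theta\zeta P_\theta-(\partial_sf)_\theta(u).$$

The first term is an isomorphism. The other two are compact, because $\zeta$ and $(\partial_sf)_\theta(u)$ belong to $H^k$, and multiplication by an element of $H^k$ is compact from $H^{k+2m}$ to $H^k$. Thus $D_u\mathcal F$ is a Fredholm operator.

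By the analytic Lyapunov–Schmidt reduction [3], all zeros of $\mathcal F$ near this point have the form

$$u=\Xi(\theta,a,b,\xi),\qquad \xi\in\ker D_u\mathcal F,$$

where $\Xi$ is analytic near a closed finite-dimensional ball $B$. On $B$, the condition $\mathcal F=0$ consists of finitely many analytic equations. We take $B$ so small that $u^+\neq0$ throughout.

Let $Y\subset B$ be the set where both $\mathcal F=0$ and (2.8) hold, and put

$$e=I_\theta(u)+\Pi\big(u^+/\|u^+\|_\theta\big).$$

The graph of $e$ over $Y$ is compact and semianalytic, so the image of $Y$ under $(\theta,e)$ is compact and subanalytic. By the observation following (2.8), every point of $Y$ satisfies $u\in\mathcal N_\theta$. Lemma 2.1(i) then gives $e\geqslant\mu(\theta)$ on $Y$.

By Lemma 3.1, finitely many of these charts cover $\mathcal K$. Let $Z$ be the union of the corresponding images and of $\mathbb T^n\times\{c+\delta\}$. Whenever $\mu(\theta)\leqslant c+\delta$, Lemma 2.5 shows that $(\theta,\mu(\theta))\in Z$. Consequently,

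$$\tilde\mu(\theta)=\min\{e;\ (\theta,e)\in Z\}\quad\text{for all }\theta,$$

and the result follows from $(S_1)$. □

The following lemma takes the place of the one-dimensional recurrence argument.

**Lemma 3.3.** *Let $\phi:\mathbb T^n\to\mathbb R$ be bounded with subanalytic graph, and let $T\subset\mathbb T^n$ be finite. There is $J$ such that every chain $\theta_0,\dots,\theta_l$ with*

$$\theta_{j+1}-\theta_j\in T,\qquad\phi(\theta_{j+1})<\phi(\theta_j)\qquad(0\leqslant j<l)\tag{3.2}$$

*has $l\leqslant J$.*

**Proof.** Suppose that arbitrarily long chains exist. Let $\Sigma\subset(\mathbb T^n)^{\mathbb Z}$ be the set of two-sided sequences each of whose finite blocks is a limit of chains satisfying (3.2). It is compact and shift invariant, and it is nonempty by compactness.

Choose $(y_j)$ in a minimal closed invariant subset of $\Sigma$. Put $\xi_j=y_j-y_0$, and let $\Omega$ be the closure of $\{\xi_j;\ j\in\mathbb Z\}$. In a compact minimal set, every forward orbit and every backward orbit is dense. Hence

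$$\{\xi_j;\ j>0\}\ \text{ and }\ \{\xi_j;\ j<0\}\ \text{ are both dense in }\Omega.\tag{3.3}$$

Since $T$ is finite, a chain sufficiently close to $(y_{-k},\dots,y_k)$ has exactly the same increments as this block. So for each $k$ there is $\sigma_k\in\mathbb T^n$ such that $j\mapsto\phi(\sigma_k+\xi_j)$ is strictly decreasing for $|j|\leqslant k$.

Apply $(S_2)$ to these points, a nonprincipal ultrafilter, and

$$\mathcal D=\{(\sigma,\xi);\ \phi(\sigma+\xi)<\phi(\sigma)\}.$$

We obtain a subanalytic set $D$ such that $\xi_j\in D$ for $j>0$ and $\xi_j\notin D$ for $j<0$.

By $(S_1)$ and (3.3), $D\cap\Omega$ is dense in $\Omega$ and is a finite union of locally closed subsets of $\Omega$. One of these subsets is somewhere dense. Being open in its closure, it contains a nonempty open subset of $\Omega$. By (3.3), this open set contains some $\xi_j$ with $j<0$, a contradiction. □

We can now prove Theorem 1.1. We may assume $\epsilon<\delta$. The set $O=\{\mu<c+\epsilon\}$ is open and nonempty, and its translates by $A\mathbb R^N$ cover $\mathbb T^n$. By compactness, there is $\ell_0$ such that for any $\theta$ and $y$ one can find $x_0\in B_{\ell_0}(y)$ with $\theta+Ax_0\in O$.

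Starting from $x_0$, move by a vector $z\in\mathbb Z^N$ with $|z|\leqslant2R+1$ whenever this strictly lowers $\mu(\theta+Ax)$. Along this process $\mu=\tilde\mu$. By Lemmas 3.2 and 3.3, it stops after at most $J$ steps, with $J$ independent of $\theta$ and $y$. We reach a point $x_*$ with $|x_*-y|\leqslant\ell_0+J(2R+1)$ such that $\theta_*=\theta+Ax_*$ satisfies

$$\mu(\theta_*)<c+\epsilon,\qquad\mu(\theta_*)\leqslant\mu(\theta_*+Az)\quad\text{for all }z\in\mathbb Z^N,\ |z|\leqslant2R+1.\tag{3.4}$$

Let $w$ be a minimizer for $\mu(\theta_*)$, and let $z$ be given by Lemma 2.4. Since $\Pi(w)<\rho^2$, we have $\int\zeta w^2>\rho$. By (2.5), the ball $B_R(z)$ must then meet $B_{R+1}(0)$, so $|z|\leqslant2R+1$. From (3.4) and (2.6),

$$\mu(\theta_*)\leqslant\mu(\theta_*+Az)\leqslant\Psi_{\theta_*}(w)=\mu(\theta_*)-\Pi(w).$$

Thus $\Pi(w)=0$, and $a=b=0$ in (2.7). It follows that $u_*=U_{\theta_*}(w)$ solves (1.3) with phase $\theta_*$. By (2.1), $u=u_*(\cdot-x_*)$ solves (1.3) with phase $\theta$, and

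$$I_\theta(u)=\mu(\theta_*)\in[c,c+\epsilon).$$

By Lemma 3.1, the functions occurring in $\mathcal K$ are smooth, tend to zero at infinity uniformly, and have $L^\infty$ norms bounded away from zero. The maximum points of their absolute values therefore lie in a fixed ball $B_{R_1}(0)$. Theorem 1.1 follows with $\ell=\ell_0+J(2R+1)+R_1$. □

**Proof of Theorem 1.2.** Section 2 applies with $m=1$, $\kappa=1$, $V\equiv1$ and $P_\theta=1$. Replacing $w$ by $|w|$ changes neither $\Psi_\theta$ nor $\Pi$, so we define $\mathcal K$ using only nonnegative minimizers. Its elements satisfy

$$u=(1+a)^{-1}\,\Gamma*\big(h_\theta u^p+b\zeta u\big),\tag{3.5}$$

where $h_\theta=h(\theta+Ax)$ and $\Gamma>0$ is the kernel of $(-\Delta+1)^{-1}$. In particular, they are positive.

The $L^\infty$ bound in Lemma 3.1 remains valid and gives a uniform $C^1$ bound. Together with compactness in $L^2$, this shows that $u\to0$ at infinity uniformly on $\mathcal K$, with $\|u\|_{L^\infty}$ bounded away from zero. Fix $\beta\in(1/p,1)$. Outside a fixed ball we have $-\Delta u+\beta^2u\leqslant0$, so $u\leqslant Ce^{-\beta|x|}$ by comparison.

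It remains to prove Lemma 3.2 in this setting. We use the fact that $u\mapsto u^p$ is analytic on functions comparable to a fixed weight, in the spirit of [7]. Let

$$\omega(x)=(1+|x|)^{-(N-1)/2}e^{-|x|}.$$

Denote by $X$ and $X_1$ the Banach spaces of continuous functions with norms $\|u/\omega\|_{L^\infty}$ and $\|e^{\beta p|x|}u\|_{L^\infty}$, respectively.

We claim that convolution with $\Gamma$ is compact from $X_1$ to $X$. Recall that $\Gamma\in L^1$, and that for $|x|\geqslant1$ the function $\Gamma$ is comparable to $\omega$ and $|\nabla\Gamma|\leqslant C\omega$. Moreover,

$$\omega(x-y)\leqslant \omega(x)(1+|y|)^{(N-1)/2}e^{|y|}.$$

Since $\beta p>1$, the convolution is bounded, and the contribution of $|y|\geqslant r$ tends to zero in operator norm as $r\to\infty$. The contribution of $|y|\leqslant r$ is compact, because the functions $y\mapsto\Gamma(x-y)/\omega(x)$ form a relatively compact subset of $L^1(B_r(0))$. Indeed, they depend continuously on $x$ and are bounded in $C^1$ for $|x|\geqslant r+1$. This proves the claim.

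By (3.5), $\mathcal K$ is thus compact in $\mathbb T^n\times\mathbb R^2\times X$, and its functions lie in the open set $\{u\in X;\ \inf u/\omega>0\}$. On that set, $u\mapsto u^p=\omega^p(u/\omega)^p$ is analytic with values in $X_1$. Hence (3.5) is an analytic equation near $\mathcal K$, and its linearization in $u$ is a compact perturbation of the identity. Its solutions belong to $H^1$ and satisfy

$$\|u\|_\theta^2=(1+a)^{-1}\int\big(h_\theta u^{p+1}+b\zeta u^2\big).$$

On the solution set, therefore, $\|u\|_\theta^2$, $\int\zeta u^2$ and $I_\theta(u)$ are restrictions of analytic functions. The Lyapunov–Schmidt argument of Lemma 3.2 now applies in $X$, and the proof ends as that of Theorem 1.1. The solutions obtained are smooth because they are positive. □
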